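\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}_N}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Tam}{\mathrm{Tam}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Eul}{\mathrm{Eul}}
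\newcommand{\rec}{\mathrm{rec}}
\newcommand{\spl}{\mathrm{sp}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}

\title{On the leading terms of Mazur--Tate elements\\ in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ and $p$ an odd prime with $E(\Q)[p]=0$. We prove the $p$-part of the leading term formula conjectured by Mazur and Tate, in every rank and at every level for which they formulated it, with the order of the Tate--Shafarevich group replaced by one $p$-adic integer that does not depend on the level. This integer has the predicted valuation if and only if Kato's main conjecture holds. We compute it in rank zero and in many cases of rank one.
\end{abstract}

\section{Introduction}

\subsection{The refined leading term conjecture}

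Let $E$ be an elliptic curve over $\Q$ of conductor $N$ and rank $r$. The conjecture of Birch and Swinnerton-Dyer makes two predictions about $L(E,s)$ at $s=1$, one for the order of vanishing and one for the leading coefficient. Mazur and Tate \cite{MT87} made the same two predictions for elements of finite group rings built from modular symbols. In their version the augmentation filtration replaces the Taylor expansion, and the height pairing takes values in a Galois group. This article is about the leading coefficient when $r$ is arbitrary.

Put $\tau=|E(\Q)_{\mathrm{tor}}|$ and fix a prime $p\nmid 2\tau$. Write $\Tam_\ell$ for the Tamagawa number at $\ell$, $\Tam$ for the product of these numbers, and $n_\ell$ for the number of non-singular points of $E$ over $\F_\ell$. Let $f$ be the newform of $E$, $\omega$ a N\'eron differential, and $\Omega=\int_{E(\mathbb R)}|\omega|$. Let $K_m$ be the largest $p$-extension of $\Q$ in $\Q(\zeta_m)$ and $G_m$ its Galois group. The Mazur--Tate element of level $m$ is
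\[
\theta_m=\sum_{a\in(\Z/m)^\times}[a/m]^+\sigma_a\in\Q[G_m],\qquad [x]^+=\frac{2\pi}{\Omega}\,\mathrm{Re}\int_0^\infty f(x+iy)\,dy .
\]
We write $I$ for the augmentation ideal of the group ring over $\Z_p$ under consideration. The use of $G_m$ is harmless, since the kernel of $\Z_p[(\Z/m)^\times]\to\Z_p[G_m]$ lies in every power of $I$.

Let $\Pi$ be the set of split-multiplicative primes dividing $m$, let $\spl(m)=|\Pi|$, and let $\Phi$ be the set of the other prime divisors of $m$. We call $m$ \emph{admissible} if $\ell^2\nmid m$ for all $\ell\in\Phi$. These are the levels at which Mazur and Tate predict a leading term.

The extended Mordell--Weil group $A$ consists of the points of $E(\Q)$ together with, for each $\ell\in\Pi$, a preimage in $\Q_\ell^\times$ under Tate uniformisation. Let $B$ be the subgroup on which the point lies in $E_1(\Q_\ell)$ for $\ell\in\Phi$ and in $E_0(\Q_\ell)$ for $\ell\notin\Pi\cup\Phi$. Mazur and Tate construct a pairing $\langle\ ,\ \rangle\colon A\times B\to G_m=I/I^2$. Let $(x_i)$ consist of lifts of a basis of $E(\Q)$ modulo torsion and of the Tate periods $q_{E,\ell}$ for $\ell\in\Pi$. Let $(y_j)$ be a basis of $B$ modulo torsion, and $\det(y/x)$ its determinant with respect to $(x_i)$. Set
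\begin{equation}\label{reg}
\Reg(\Pi,\Phi)=J\cdot\det\big(\langle x_i,y_j\rangle\big),\qquad
J=\frac{\prod_{\ell\notin\Pi}\Tam_\ell\cdot\prod_{\ell\in\Phi}n_\ell}{\tau^2\cdot\det(y/x)}\in\Z_p .
\end{equation}
By a count of indices, this is the product of the index $j$ and the discriminant of \cite[Ch.~2]{MT87}. The `corrected discriminant' is
\begin{equation}\label{disc}
\Disc_m=\sum_{\Psi\subseteq\Phi}(-1)^{|\Psi|}\Big(\prod_{\ell\in\Phi\setminus\Psi}(\ell-1)\Big)\Reg(\Pi,\Psi).
\end{equation}
Here $\Reg(\Pi,\Psi)$ is formed at level $m_\Psi=m/\prod_{\ell\in\Phi\setminus\Psi}\ell$ and then lifted to level $m$. The factors $\ell-1$ remove the dependence on the lift.

\begin{conj}[{$p$-part of \cite[Conj.~4]{MT87}}]\label{conj}
If $m$ is admissible, then $\theta_m\in I^{r+\spl(m)}$ and
\[
\theta_m\equiv|\Sha(E/\Q)|\cdot\Disc_m \pmod{I^{r+\spl(m)+1}}.
\]
\end{conj}

Let $r_p\ge r$ be the corank of the $p^\infty$-Selmer group of $E$ over $\Q$. The contributions of the rank and of $\Pi$ to the order of vanishing were studied by Ota \cite{Ota} and by Bergunde and Gehrmann \cite{BG}. Bullach and Honnor \cite{BH} combined them, assuming that $p>3$, that the image of Galois contains $\mathrm{SL}_2(\Z_p)$, and some conditions at $p$. Their first main theorem gives $\theta_m\in I^{r_p+\spl(m)}$, with two further zeros for each of certain primes dividing $m$. Their second gives $\theta_m$ modulo $I^{\spl(m)+1}$ when $\Phi=\emptyset$, which is \cite[Conj.~6]{MT87}. That congruence reads $0\equiv0$ if $r>0$. They suggest that the full congruence might be proved up to a unit if one assumes the Birch--Swinnerton-Dyer conjecture.

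The closest result in positive rank is due to Burns, Kurihara and Sano \cite{BKS}. They deduce Conjecture \ref{conj} from the Birch--Swinnerton-Dyer conjecture and their generalised Perrin-Riou conjecture. They require that $(m,N)=1$, that the representation on $E[p]$ is surjective, and that $p\nmid 6mN\cdot\Tam\cdot\prod_{\ell\mid pmN}n_\ell$. Under these hypotheses, a constant like the one below is implicit in their `determinantal zeta element'. For analogues over function fields and for Heegner points, see \cite{Tan} and \cite{CS}.

In \S\,\ref{s:pairing} we define $\Disc_m\in I^{r_p+\spl(m)}/I^{r_p+\spl(m)+1}$ by means of a fixed basis of the compact Selmer group. If $\Sha[p^\infty]$ is finite, then $r_p=r$ and this is the element (\ref{disc}). Our main result makes no assumption on the rank, on $\Sha$, on the reduction of $E$, or on the image of Galois beyond $p\nmid\tau$.

\begin{thm}\label{main}
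Let $E$ be an elliptic curve over $\Q$ and $p$ an odd prime with $E(\Q)[p]=0$.
\begin{enumerate}
\item[(a)] There is a unique $c\in\Z_p$ such that, for every admissible $m$, one has $\theta_m\in I^{r_p+\spl(m)}$ and
\[
\theta_m\equiv c\cdot\Disc_m\pmod{I^{r_p+\spl(m)+1}}.
\]
\item[(b)] The order of $\Sha[p^\infty]_{/\mathrm{div}}$ divides $c$. The quotient is a unit if and only if Kato's main conjecture holds for $E$ over the cyclotomic $\Z_p$-extension of $\Q$.
\item[(c)] Suppose $c\ne0$. Let $m$ be admissible and let $b(m)$ be the number of good primes $\ell\mid m$ with $a_\ell=2$. For all primes $q$ in a set of positive density,
\[
\theta_{mq}\notin I^{r_p+\spl(m)+2b(m)+1}.
\]
If none of these $b(m)$ primes is $1$ modulo $p$, then $\theta_{mq}\in I^{r_p+\spl(m)+2b(m)}$.
\end{enumerate}
\end{thm}

\begin{rk}
(a) Part (c) shows that the exponent found in \cite{BH} is attained whenever $c\neq 0$.

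(b) Suppose $r_p=r>0$, and that Conjecture \ref{conj} holds at one level at which $\Disc_m$ has order $p^k$. By part (a) it then holds at every admissible level at which $G_m$ is killed by $p^k$.

(c) Part (a) extends to levels that involve arbitrary powers of the primes $\ell\ne p$ (Remark \ref{rk:levels}). Unlike \cite{BH}, we do not treat levels divisible by $p^2$ unless $p$ is split-multiplicative.
\end{rk}

Our second result concerns the value of $c$. Put $\Sha_{\mathrm{an}}=\tau^2L^{(r)}(E,1)/(r!\,\Omega\,\Reg_\infty\Tam)$, where $\Reg_\infty$ is the N\'eron--Tate regulator. If $E$ has analytic rank one and $P$ generates $E(\Q)$ modulo torsion, then \emph{Perrin-Riou's formula} \cite{PR93} for Kato's class (see \S\,\ref{s:kato}) is the equality
\begin{equation}\label{PR}
z_{\Q,\Sigma}=\frac{L_\Sigma'(E,1)}{\Omega\,\Reg_\infty}\log_\omega(P)\cdot P .
\end{equation}
It is known if $E$ is semistable and $p\ge5$ is supersingular \cite{Buy}, and if $E$ has no CM, $p$ is good ordinary and $E[p]$ is irreducible \cite[Thm.~1.1.5]{BPS}.

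\begin{thm}\label{main2}
Let $c$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(a)] If $r_p=0$, then $c=\Sha_{\mathrm{an}}$.
\item[(b)] Suppose $\Sha[p^\infty]$ is finite and $p$ is good ordinary, with unit root $\alpha$. Then the $p$-adic $L$-function and the $p$-adic regulator of \cite{MTT} satisfy
\[
L_p^{(r)}(E,1)/r!=c\cdot(1-\alpha^{-1})^2\,\Reg_p\,\Tam/\tau^2 .
\]
\item[(c)] If $E$ has analytic rank one, then $c=\Sha_{\mathrm{an}}$ if and only if (\ref{PR}) holds.
\end{enumerate}
\end{thm}

Kato's main conjecture is known for semistable curves at good primes $p\ge11$ \cite{Kato,SU,BSTW}, and in many other cases (see \cite{CLW,Xu}). We therefore obtain the following.

\begin{cor}
Let $E$ be semistable and $p\ge11$ a prime of good reduction.
\begin{enumerate}
\item[(a)] If $\Sha(E/\Q)$ is finite, then Conjecture \ref{conj} holds up to a unit of $\Z_p$ that is independent of $m$.
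\item[(b)] If $E$ has analytic rank at most one, then Conjecture \ref{conj} holds for all admissible $m$ if and only if $|\Sha(E/\Q)|=\Sha_{\mathrm{an}}$.
\end{enumerate}
\end{cor}

A proof of the last equality is announced in \cite{Ope}; we do not use it. We fall short of the full conjecture in the following respects. We do not treat $p=2$, and in rank one we depend on (\ref{PR}). For $r\ge2$ we do not prove that $c=|\Sha(E/\Q)|$. By Theorem \ref{main2}\,(b), at a good ordinary prime this equality implies the $p$-adic Birch--Swinnerton-Dyer formula, and is equivalent to it if $\Reg_p\neq0$.

\subsection{Overview of proof strategy}

As in \cite{BKS,BH}, we express a modified Mazur--Tate element as a multiple of the determinant of a Selmer complex. The leading term of such a determinant is a constant times the determinant of a Bockstein map. In \S\,\ref{s:selmer} we identify this map with the Mazur--Tate pairing. Comparisons of this kind were made under local hypotheses in \cite{BD,Tan,BMC}. We avoid these hypotheses by working with extensions of $E$ by $\mathbb G_m$, in the manner of Schneider \cite{Sch} and Nekov\'a\v r \cite[Ch.~11]{Nek}.

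This yields a constant $c_\Pi$ for each set $\Pi$. We do not compare these constants by a local computation. Instead, we show in \S\,\ref{s:aux} that the pairing is non-degenerate, up to a bounded error, for suitable cyclic fields of large degree and prime conductor. In these fields the primes of $\Pi$ are unramified, so the trivial zeros come from the norm relations. This forces all the $c_\Pi$ to agree. It also gives the uniqueness of $c$ and Theorem \ref{main}\,(c).

The global input is that Kato's class lies in the determinant of Galois cohomology (Theorem \ref{thm:det}). For $p>3$ and large image this is due to Bullach and Burns \cite{BB}, under a condition at $p$. Over the cyclotomic $\Z_p$-extension of $\Q$, reducible $E[p]$ was treated by Wuthrich \cite{Wu}. The idea of removing the large image hypothesis by patching tame primes that are chosen by means of commutators is due to \cite{Ope}, to Fan and Wan, and to Xu; see \cite[\S\S\,1.5, 1.7]{Xu}. We need an equivariant version, and prove it in \S\,\ref{s:kato}. The local points of \S\,\ref{s:local} go back to Kobayashi \cite{Kob} and Otsuki \cite{Ots}, and also appear in \cite{BH}.

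\subsection{General notation}

Put $T=T_pE$ and $V=T\otimes\Q_p$. Let $\fS\subseteq H^1(\Q,T)$ be the compact Selmer group, which is free of rank $r_p$. We write $X^\wedge$ for the pro-$p$ completion of $X$, $K_\ell$ for $K\otimes\Q_\ell$, and $\Q_\infty=\bigcup\Q_{(n)}$ for the cyclotomic $\Z_p$-extension, with group $\Gamma$. Set $\one(\ell)=1$ if $\ell\nmid N$ and $\one(\ell)=0$ otherwise, and $\Eul_\ell(X)=1-a_\ell\ell^{-1}X+\one(\ell)\ell^{-1}X^2$. Thus $\Eul_\ell(1)=n_\ell/\ell$.

We put $\zeta_m=e^{2\pi i/m}$ and $\sigma_a(\zeta_m)=\zeta_m^a$, and fix an embedding $\overline\Q\subset\overline{\Q}_p$. The reciprocity map $\rec_\ell$ is normalised so that $u\in\Z_\ell^\times$ acts on $\mu_{\ell^\infty}$ by $u$. Hence $\rec_\ell(\ell)=\sigma_\ell^{-1}$ in a field unramified at $\ell$. Characters $\chi$ are viewed as primitive Dirichlet characters, with conductor $f_\chi$ and Gauss sum $\mathfrak g(\chi)$, and $L(E,\chi,s)=\sum a_n\chi(n)n^{-s}$.

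The letter $\Sigma$ denotes a finite set of primes containing those dividing $pN$. As a subscript on an $L$-series it means that the Euler factors at $\Sigma$ are removed. The group $G_{K,\Sigma}$ is the Galois group of the maximal extension of $K$ unramified outside $\Sigma$ and $\infty$, and $G_\Sigma=G_{\Q,\Sigma}$. We write $C^\bullet$ for continuous cochains and $\RG_c$ for cohomology of $G_\Sigma$ with compact support. For an abelian $p$-extension $K/\Q$ with group $G$, we put $R=\Z_p[G]$ and give $W_R=W\otimes R$ the diagonal Galois action. The cohomology of $W_R$ is that of $W$ over $K$, with $\sigma\in G$ acting as $\sigma^{-1}$. A subscript $0$ on an element, matrix or complex over $R$ denotes base change along the augmentation. We use the results on perfectness, base change and duality of \cite[Chs.~4, 5]{Nek} without comment.

\section{Nekov\'a\v r--Selmer complexes and the Mazur--Tate pairing}\label{s:selmer}

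In this section we attach a square matrix over $R$ to a choice of local conditions, and show that its first-order term is the Mazur--Tate pairing.

\subsection{Selmer complexes}

\begin{defn}
A \emph{datum} $(K,\Pi,\Phi)$ consists of a set $\Pi$ of split-multiplicative primes, a finite set $\Phi$ of primes disjoint from $\Pi$, and a finite abelian $p$-extension $K/\Q$ that is unramified outside $\Pi\cup(\Phi\setminus\{p\})$.
\end{defn}

Fix a datum and a set $\Sigma\supseteq\Pi\cup\Phi$. Put $\rho=r_p+|\Pi|$. For $\ell\notin\Pi$ let $i(\ell)$ be $1$ if $\ell\in\Phi$ and $0$ otherwise. For a submodule $H$ of $H^1(\Q_\ell,W_R)$, let $U(H)\subseteq C^\bullet(\Q_\ell,W_R)$ consist of all $0$-cochains and of the $1$-cocycles with class in $H$. In the cases we use, $H^0(\Q_\ell,W_R)=0$ and so $U(H)\cong H[-1]$. Define subcomplexes of $C^\bullet(\Q_\ell,T_R)$ by
\[
U_\ell=\begin{cases}C^\bullet(\Q_\ell,\Z_p(1)_R)&\text{if }\ell\in\Pi,\\ U\big(E_{i(\ell)}(K_\ell)^\wedge\big)&\text{if }\ell\in\Sigma\setminus\Pi,\end{cases}
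\]
where $\Z_p(1)\subset T$ comes from Tate uniformisation. The Selmer complex
\[
C=C(K,\Pi,\Phi)=\mathrm{cone}\Big(C^\bullet(G_\Sigma,T_R)\oplus\bigoplus_{\ell\in\Sigma}U_\ell\to\bigoplus_{\ell\in\Sigma}C^\bullet(\Q_\ell,T_R)\Big)[-1]
\]
lies in an exact triangle
\begin{equation}\label{tri}
\RG_c(T_R)\to C\to\bigoplus_{\ell\in\Sigma}U_\ell\to .
\end{equation}
From now on $B=B(\Pi,\Phi)$ denotes the $\Z_p$-module of tuples $(y,(y_\ell)_{\ell\in\Pi})$, where $y\in\fS$ lies in $E_{i(\ell)}(\Q_\ell)^\wedge$ for all $\ell\notin\Pi$, and $y_\ell\in(\Q_\ell^\times)^\wedge$ is a preimage of $y$. It is an extension of a submodule of finite index of $\fS$ by the free module on the $q_{E,\ell}$. So it is free of rank $\rho$.

\begin{lem}\label{lem:complex}\leavevmode
\begin{enumerate}
\item[(a)] The complex $C$ is perfect, and its formation commutes with passage to subfields of $K$.
\item[(b)] One has $H^1(C_0)=B$, and $C$ is represented by a square matrix $R^n\to R^n$ in degrees $1$ and $2$.
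\item[(c)] The triangle (\ref{tri}) induces an exact sequence $0\to\Z_p^\Pi\to\Hom(H^2(C_0),\Z_p)\to\fS\to0$.
\item[(d)] If $\Pi=\Phi=\emptyset$, then $|H^2(C_0)_{\mathrm{tor}}|$ is a unit multiple of $|\Sha[p^\infty]_{/\mathrm{div}}|\cdot\Tam/[\fS:B]$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\ell\in\Phi\setminus\{p\}$, then $E_1(K_\ell)^\wedge=0$. Every other $\ell\notin\Pi$ is unramified in $K$. Then $E_{i(\ell)}(K_\ell)$ is cohomologically trivial by Lang's theorem and smoothness, so the trace identifies its derived coinvariants with its invariants. This proves (a).

The equality $H^1(C_0)=B$ follows from the definition, because $H^0(\Q_\ell,T)=0$. The group $H^3_c(T)$ is dual to $E(\Q)[p^\infty]=0$. Thus $C_0$ has cohomology only in degrees $1$ and $2$, and $H^1(C_0)$ is torsion-free. So the minimal representative of $C$ over the local ring $R$ lies in degrees $1$ and $2$. The Euler characteristics of $\RG_c(T)$, of $U_{p,0}$ and of the other $U_{\ell,0}$ are $1$, $-1$ and $0$. This proves (b).

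By (\ref{tri}), $H^2(C_0)$ is an extension of $\bigoplus_{\ell\in\Pi}H^2(\Q_\ell,\Z_p(1))=\Z_p^\Pi$ by the cokernel of $\bigoplus H^1(U_{\ell,0})\to H^2_c(T)$. By duality, $\Hom(H^2_c(T),\Z_p)=H^1(G_\Sigma,T)$. The image of $H^1(U_{\ell,0})$ has finite index in $E(\Q_\ell)^\wedge$, so the classes orthogonal to all these images form $\fS$. This proves (c). Claim (d) follows from the same description and the Cassels--Poitou--Tate sequence
\[
\fS\to\bigoplus_{\ell\in\Sigma}E(\Q_\ell)^\wedge\to H^2_c(T)\to\mathrm{Sel}_{p^\infty}(E/\Q)^\vee\to0.\qedhere
\]
\end{proof}

\subsection{The pairing}\label{s:pairing}

Fix a basis $x_1,\dots,x_{r_p}$ of $\fS$. For each $i$ and $\ell$, fix a point of $E(\Q_\ell)$ whose Kummer class is $x_i$. If $r_p=r$, we use a basis of $E(\Q)$ modulo torsion for both purposes. At split-multiplicative $\ell$, also fix preimages of these points in $\Q_\ell^\times$. Then each $x_i$ is an element of $B\otimes\Q_p$. We complete these elements to a basis $x_1,\dots,x_\rho$ by adding the $q_{E,\ell}$ for $\ell\in\Pi$. The element $q_{E,\ell}$ has trivial class and trivial local points, with preimage $q_{E,\ell}$ at $\ell$ and $1$ elsewhere.

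Let $x$ be one of $x_1,\dots,x_\rho$. By the Weil pairing, its class defines an extension of $G_\Sigma$-modules
\[
0\to\Z_p(1)\to T_x\to T\to0 .
\]
Its local point at $\ell$ defines an extension $\cG$ of the connected N\'eron model over $\Z_\ell$ by $\mathbb G_m$. This is a fibre of the Poincar\'e biextension \cite{MT83}, and its Tate module is $T_x$. For $\ell\in\Pi$, the preimage in $\Q_\ell^\times$ defines an analytic homomorphism $s_\ell\colon\mathbb G_m\to\cG$ that lifts Tate uniformisation. By compactness, $s_\ell(\Z_\ell^\times)\subseteq\cG(\Z_\ell)$. We write $\cG_0$ for the group of integral points of $\cG$ and $\cG_1$ for the kernel of reduction.

Given $y\in B$, choose local lifts $\tilde y_\ell\in H^1(\Q_\ell,T_x)$ of $y$ as follows:
\[
\tilde y_\ell=s_\ell(y_\ell)\quad(\ell\in\Pi),\qquad \tilde y_\ell\in\cG_{i(\ell)}(\Q_\ell)^\wedge\quad(\ell\in\Sigma\setminus\Pi).
\]
Since $H^2(G_\Sigma,\Z_p(1))$ injects into the sum of its localisations at $\Sigma$, there is also a global lift $\tilde y\in H^1(G_\Sigma,T_x)$. The difference $w_\ell=\tilde y-\tilde y_\ell$ lies in $H^1(\Q_\ell,\Z_p(1))=(\Q_\ell^\times)^\wedge$, and we put
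\begin{equation}\label{pair}
\langle x,y\rangle=\prod_{\ell\in\Sigma}\rec_\ell(w_\ell)\in G=I/I^2 .
\end{equation}
By the reciprocity law and the ramification conditions on $K$, this does not depend on the lifts or on $\Sigma$.

For rational points one can take $\tilde y\in\cG(\Z[1/\Sigma])$. The three kinds of local lift are then the split-multiplicative, tame and unramified trivialisations of \cite[Ch.~2]{MT87}, so (\ref{pair}) is the definition of the Mazur--Tate pairing. We identify $E$ with its dual as is done there, so that
\begin{equation}\label{qpair}
\langle q_{E,\ell},y\rangle=\rec_\ell(y_\ell).
\end{equation}
In general we define $J$, $\Reg(\Pi,\Phi)$ and $\Disc_m$ by (\ref{reg}) and (\ref{disc}), with $(y_j)$ any $\Z_p$-basis of $B$.

\subsection{Bockstein morphisms}

The sequence $0\to I/I^2\to R/I^2\to\Z_p\to0$ gives a Bockstein map $\beta\colon H^1(C_0)\to H^2(C_0)\otimes I/I^2$.

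\begin{prop}\label{prop:bock}
There is a basis $\delta_1,\dots,\delta_\rho$ of $\Hom(H^2(C_0),\Z_p)$ with $\delta_i(\beta(y))=\langle x_i,y\rangle$ for all $y\in B$. It is independent of $K$ and compatible with change of $\Phi$. On $H^2_c(T)$, the map $\delta_i$ is the duality pairing with the class of $x_i$, up to a universal sign.
\end{prop}

\begin{proof}
Let $x=x_i$. We give $T_x$ the local condition $s_\ell(U_\ell)$ at $\ell\in\Pi$ and $U(\cG_{i(\ell)}(K_\ell)^\wedge)$ elsewhere. We give $\Z_p(1)$ the condition $0$ at $\ell\in\Pi$. Elsewhere we give it the condition defined by the units of $K_\ell$ if $i(\ell)=0$, and by the principal units if $i(\ell)=1$. For each $\ell$ the three conditions form a short exact sequence, and hence so do the three Selmer complexes. Writing $C'$ for the Selmer complex of $\Z_p(1)$, we obtain a morphism $\partial\colon C\to C'[1]$ in the derived category of $R$.

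The local conditions for $\Z_p(1)$ have no cohomology above degree one. So the top cohomology of $C'$ is $H^3(C')$, which the sum of the local invariants identifies with $\Z_p$. Let $\delta_i\colon H^2(C_0)\to\Z_p$ be induced by $\partial$. On $H^2_c(T)$ it is the connecting map of $T_x$, that is, the cup product with $\pm x$. If $x=q_{E,\ell}$, then $T_x$ is split, and $s_\ell$ differs from the splitting by $\pm\mathrm{id}_{\Z_p(1)}$. So $\delta_i$ is $\pm$ the $\ell$-th coordinate of $H^2(C_0)\to\Z_p^\Pi$. By Lemma \ref{lem:complex}\,(c), the $\delta_i$ form a basis.

We compute $\partial y$ by lifting $y$ with $\tilde y$ and the $\tilde y_\ell$. This shows that $\partial y$ is the image of $\pm(w_\ell)_\ell$ under $\bigoplus\RG(\Q_\ell,\Z_p(1))[-1]\to C'_0$. Bockstein maps are natural in the complex of $R$-modules. That of $\RG(\Q_\ell,\Z_p(1)_R)$ is the cup product with the character $G_{\Q_\ell}\to G$, which is $\pm\rec_\ell$ by local class field theory. Therefore $\delta_i(\beta(y))=\pm\langle x,y\rangle$ with a universal sign, which we absorb into $\delta_i$.
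\end{proof}

\begin{rk}\label{rk:general}
The computation of $\delta_i\circ\beta$ uses only that the local conditions form short exact sequences, and that those for $\Z_p(1)$ have no cohomology above degree one. It applies to any extension of a module $W$ by $\cO(1)$ with such conditions, where $\cO$ is $\Z_p$ or $\F_p[[\Gamma]]$.
\end{rk}

\section{Auxiliary primes}\label{s:aux}

We show that the pairing attached to a field of prime conductor $q$ is governed by the Frobenius element at $q$, and that it can be made non-degenerate.

\subsection{Frobenius matrices}

We treat two cases together.
\begin{enumerate}
\item[(I)] $\cO=\Z_p$ and $W=T$.
\item[(II)] $E[p]$ is irreducible, $\cO=\F_p[[\Gamma]]$, and $W=E[p]\otimes\cO$, where Galois acts on the factor $\cO$ by the inverse of the tautological character.
\end{enumerate}
Let $\cQ$ be the fraction field of $\cO$, and $W^*=\Hom_\cO(W,\cO(1))$ with $\cO(1)=\cO\otimes\Z_p(1)$. Fix a generator of $\Z_p(1)$. Let $x_1,\dots,x_u\in H^1(G_\Sigma,W^*)$ and $y_1,\dots,y_v\in H^1(G_\Sigma,W)$ be two linearly independent families. Let $W_i$ be the extension of $W$ by $\cO(1)$ defined by $x_i$, and suppose given cocycles $\tilde y_{ij}$ with values in $W_i$ that lift the $y_j$.

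Call $g\in G_\Sigma$ \emph{regular} if it fixes $\mu_{p^\infty}$ and has no eigenvalue $1$ on $V$ in case (I), or on $E[p]$ in case (II). For such $g$ there is a unique $g$-equivariant retraction $\pi_g\colon W_i\otimes\cQ\to\cQ(1)=\cQ$. We define
\[
h(g)=\big(\pi_g(\tilde y_{ij}(g))\big)_{i,j}\in M_{u\times v}(\cQ).
\]

\begin{lem}\label{lem:frob}\leavevmode
\begin{enumerate}
\item[(a)] In case (I), suppose that $u=v$ and $y_j=\Tam\cdot x_j$ for all $j$. Then there is a regular $g$ such that $\det h(g)\neq0$ and the Kummer cocycle of each $\ell\in\Sigma$ is non-zero at $g$.
\item[(b)] In case (II), the matrices $h(g)$ span $M_{u\times v}(\cQ)$.
\end{enumerate}
\end{lem}

\begin{proof}
The representation $V$, respectively $E[p]$, is irreducible and odd, hence absolutely irreducible. Regular elements exist. Indeed, otherwise the normal subgroup fixing $\mu_{p^\infty}$, which acts with determinant one, would act unipotently and hence trivially. The image of Galois would then be abelian.

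Let $F$ be the field cut out by $W$ and $\mu_{p^\infty}$. The group $\Gal(F/\Q)$ has a central element that acts on $W$ and $W^*$ by scalars different from $1$. In case (I) take a homothety other than $\pm1$, which exists by Serre's open image theorem or by the theory of complex multiplication. In case (II) take an element that is trivial on $E[p]$ and non-trivial in $\Gamma$. Its two scalars are distinct, so $W_\cQ\not\cong W^*_\cQ$ in case (II). By Sah's lemma, the $x_i$ and the $y_j$ remain linearly independent on $G_{F,\Sigma}$.

The values of $(y_j)_j$ on $G_{F,\Sigma}$ span a subrepresentation of $W_\cQ^v$. By absolute irreducibility, a proper one would give a linear relation among the $y_j$. So they span $W_\cQ^v$. In case (II), the same argument shows that the values of $((x_i)_i,(y_j)_j)$ span $(W_\cQ^*)^u\oplus W_\cQ^v$. In case (I), the homothety acts non-trivially on $\Q_p(1)$, so the Kummer cocycles of the $\ell\in\Sigma$ are also independent on $G_{F,\Sigma}$. Multiplying a regular $g$ by an element of $G_{F,\Sigma}$, we can make them all non-zero at $g$.

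A commutator $\gamma=[\gamma_1,\gamma_2]$ of elements of $G_{F,\Sigma}$ acts trivially on each $W_i$, and the Kummer cocycles vanish on it. The cocycle relation gives
\begin{equation}\label{comm}
h(g\gamma)-h(g)=\big(\tilde y_{ij}(\gamma)\big)_{i,j}=\pm\big(x_i(\gamma_1)(y_j(\gamma_2))-x_i(\gamma_2)(y_j(\gamma_1))\big)_{i,j}.
\end{equation}
The right side is bilinear in the values at $\gamma_1$ and at $\gamma_2$. So in case (II) these matrices span $M_{u\times v}(\cQ)$, which proves (b).

In case (I), their span contains the matrix obtained from the values $(\lambda_ie_1)_i$ and $(\lambda_ie_2)_i$, for any $\lambda\in\Q_p^u$ and a basis $e_1,e_2$ of $V$. As the Weil pairing is alternating, this is a non-zero multiple of $(\lambda_i\lambda_j)$. So the span contains all symmetric matrices. The additive group generated by the matrices (\ref{comm}) is Zariski dense in its span, and thus contains an invertible matrix $h'$. Then $\det(h(g)+kh')\ne0$ for some $k\in\Z$, which proves (a).
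\end{proof}

Let $g$ be regular. By the Chebotarev density theorem there are primes $q_n\equiv1\pmod{p^n}$ outside $\Sigma$ with Frobenius elements $\phi_n$ converging to $g$. Let $F_n$ be the subfield of $\Q(\zeta_{q_n})$ of degree $p^n$. We identify $\Gal(F_n/\Q)$ with $\mu_{p^n}=\Z/p^n$ by the power residue symbol. Then, for a unit $w$ at $q_n$, the element $\rec_{q_n}(w)$ is the value of the Kummer cocycle of $w$ at $\phi_n$.

\begin{lem}\label{lem:limit}
Suppose that $y_j$ is trivial at every $q_n$. Then the restriction of $\tilde y_{ij}$ at $q_n$ comes from an unramified class $w_n\in H^1(\Q_{q_n},\cO(1))$, and $\rec_{q_n}(w_n)\in\cO/p^n$ converges to $h(g)_{ij}$.
\end{lem}

\begin{proof}
At $q_n$ we can write $\tilde y_{ij}=w_n+dt_n$, with $t_n\in W_i$ and $w_n$ an unramified cocycle with values in $\cO(1)$. Then $w_n(\phi_n)=\pi_g(\tilde y_{ij}(\phi_n))-\pi_g((\phi_n-1)t_n)$. The last term tends to zero, because $\pi_g\circ(g-1)=0$ and $W_i$ is compact.
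\end{proof}

\subsection{Non-vanishing of regulators}

For a cyclic group of order $p^n$, a generator identifies each $I^k/I^{k+1}$ with $k\geq1$ with $\Z/p^n$, compatibly with products. A sequence of elements of $\Z/p^n$ or $\Z_p$ has \emph{bounded valuation} if, for some $e$, its terms are eventually not divisible by $p^e$.

\begin{prop}\label{prop:nondeg}
Given $\Sigma$, there is a regular $g$ such that, for all $q_n$ and $F_n$ as above, the following sequences have bounded valuation: $n_{q_n}$; $a_{q_n}-2$; $\sigma_\ell-1\in I/I^2$ for each $\ell\in\Sigma$; and $\det(\langle x_i,y_j\rangle)$ for the datum $(F_n,\emptyset,\{q_n\})$, where $(y_j)$ is a basis of $B(\emptyset,\{q_n\})$.
\end{prop}

\begin{proof}
The classes $\Tam\cdot x_j$ lie in $B(\emptyset,\emptyset)$. Choose global lifts $\tilde y_{ij}$ of them to $T_{x_i}$ as in \S\,\ref{s:pairing}. After changing these by elements of $\Z[1/\Sigma]^\times\otimes\Z_p$, we may assume that $w_\ell$ has valuation zero for every $\ell\in\Sigma$. Take $g$ from Lemma \ref{lem:frob}\,(a), and put $k=\det(1-g\mid T)\ne0$. Both $n_{q_n}$ and $2-a_{q_n}$ converge to $k$, and $\sigma_\ell$ converges to the value at $g$ of the Kummer cocycle of $\ell$. This settles the first three sequences.

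For large $n$, the class $k\,\Tam\cdot x_j$ is trivial at $q_n$ and so lies in $B(\emptyset,\{q_n\})$. Only $q_n$ contributes to (\ref{pair}), so $\langle x_i,k\,\Tam\cdot x_j\rangle$ converges to $k\,h(g)_{ij}$ by Lemma \ref{lem:limit}. The determinant of this matrix therefore has bounded valuation. It is a multiple of $\det(\langle x_i,y_j\rangle)$.
\end{proof}

\section{Kato's Euler system and determinants}\label{s:kato}

\subsection{Statement of the result}

Let $L/\Q$ be a finite abelian $p$-extension unramified outside $\Sigma\setminus\{p\}$. Put $L_\infty=L\Q_\infty$ and $\Lambda=\Z_p[[\Gal(L_\infty/\Q)]]$. Every finite abelian $p$-extension of $\Q$ lies in such an $L_\infty$. Write $\bH^i(T)=\varprojlim H^i(G_{K,\Sigma},T)$ and $\bH^2_{\mathrm{loc}}=\varprojlim H^2(K_p,T)$, with limits over the number fields $K\subset L_\infty$.

\begin{thm}[Kato]\label{thm:kato}
There are classes $z=(z_{K,\Sigma})_K\in\bH^1(T)\otimes\Q_p$ with the following properties.
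\begin{enumerate}
\item[(a)] They are compatible with corestriction as $L$ varies, and $z_{K,\Sigma\cup\{q\}}=\Eul_q(\sigma_q^{-1})z_{K,\Sigma}$ for $q\notin\Sigma$. For each character $\chi$ of $\Gal(K/\Q)$,
\[
\sum_\sigma\chi(\sigma)\,\sigma\exp^*_\omega(z_{K,\Sigma})=L_\Sigma(E,\chi,1)/\Omega .
\]
\item[(b)] There is a Galois-stable lattice $T_\bullet\subset V$, independent of $L$ and $\Sigma$, such that $T_\bullet^-=T^-$ and $(e_1-\sigma_{e_1})(e_2-\sigma_{e_2})z\in\bH^1(T_\bullet)$. Here the minus sign refers to complex conjugation, and $e_1,e_2>1$ are any integers that are congruent to $1$ modulo $N$ and prime to $6$ and to $\Sigma$.
\item[(c)] The module $\bH^2(T)$ is torsion. For each height-one prime $\mathfrak P\not\ni p$ of $\Lambda$,
\[
\mathrm{length}\,\bH^2(T)_{\mathfrak P}\le\mathrm{length}\big(\bH^1(T)_{\mathfrak P}/\Lambda_{\mathfrak P}z\big)+\mathrm{length}\,(\bH^2_{\mathrm{loc}})_{\mathfrak P}.
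\]
\end{enumerate}
\end{thm}

\begin{proof}
Claims (a) and (b) are \cite[(8.1.3), Prop.~8.12, Thms.~6.6, 9.7, 13.6]{Kato}, applied to an element $\xi\in\mathrm{SL}_2(\Z)$ whose modular symbol generates the plus part of Kato's lattice $V_{\Z_p}(f)$. The lattice $T_\bullet$ is $V_{\Z_p}(f)(1)$. Normalising by $\omega/\Omega$ amounts to embedding it in $V$ so that $T_\bullet^-=T^-$. That $z$ has bounded denominators, and claim (c), are \cite[Thms.~12.4, 12.5]{Kato} for the twists of $f$ by the characters of $\Gal(L/\Q)$. Kato works over $\Z[1/p]$. Passing to $\Z[1/\Sigma]$ multiplies $z$ and the characteristic ideal of $\bH^2$ by the same Euler factors.
\end{proof}

Since $E(\Q)[p]=0$, the complex that computes the $\bH^i(T)$ is represented by a matrix $D\colon\Lambda^{t+1}\to\Lambda^t$ in degrees $1$ and $2$. Define $z^{\mathrm b}\in\ker D=\bH^1(T)$ by $z^{\mathrm b}\cdot v=\det(D^{\mathrm t}\,|\,v)$ for all column vectors $v$. Its entries are the signed maximal minors of $D$. As $\bH^2(T)$ is torsion, $z=\eta z^{\mathrm b}$ for a unique $\eta$ in the total ring of fractions of $\Lambda$.

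Adding a prime $q$ to $\Sigma$ replaces $D$ by a block triangular matrix whose new block has determinant $\Eul_q(\sigma_q^{-1})$. So $\eta$ is independent of $\Sigma$ up to a unit. Wherever $\Lambda$ localises to a discrete valuation ring, $\bH^1(T)/\Lambda z^{\mathrm b}$ and $\bH^2(T)$ have the same length. Kato's main conjecture over $\Q_\infty$ therefore says that $\eta$ is a unit for $L=\Q$.

\begin{thm}\label{thm:det}
One has $\eta\in\Lambda$.
\end{thm}

\subsection{The proof of Theorem \ref{thm:det}}

The ring $\Lambda$ is Cohen--Macaulay, so we may check integrality at height-one primes. The only such prime containing $p$ is the kernel $\p$ of $\Lambda\to\cO=\F_p[[\Gamma]]$. The element $e=(e_1-\sigma_{e_1})(e_2-\sigma_{e_2})$ is a unit of $\Lambda_\p$.

\medskip\noindent\emph{The prime $\p$ when $E[p]$ is reducible.}
Let $M$ be a composition factor of $E[p]$. By the Ferrero--Washington theorem for the abelian field $\Q(M,\mu_p)$, the group $\bH^2(M)$ is finite (cf.\ \cite[\S\,3]{CoSu}). By the Euler characteristic formula, $\bH^1(M)_\p$ is then free of rank $\dim M^-$ over $\Lambda_\p/p$. Likewise, for every stable lattice $T'$, one has $\bH^2(T')_\p=0$, and $\bH^1(T')_\p$ is free of rank one. So if $T''\subset T'$ has index $p$, then $\bH^1(T'')_\p=[T'^-:T''^-]\,\bH^1(T')_\p$. Any two stable lattices are linked by such inclusions. Hence $z\in\bH^1(T_\bullet)_\p=\bH^1(T)_\p=\Lambda_\p z^{\mathrm b}$.

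\medskip\noindent\emph{The prime $\p$ when $E[p]$ is irreducible.}
Now $T_\bullet=T$, and we are in case (II) of \S\,\ref{s:aux}. We take $D$ to be minimal. Modulo $\p$ it represents $\RG(G_\Sigma,W)$. Let $u=\dim_\cQ H^2(G_\Sigma,W)\otimes\cQ$. If $u=0$, then $z^{\mathrm b}$ generates $\bH^1(T)_\p$ and we are done.

Otherwise choose $y_1,\dots,y_{u+1}\in H^1(G_\Sigma,W)$ and $x_1,\dots,x_u\in H^1_c(W^*)\subseteq H^1(G_\Sigma,W^*)$ that give bases over $\cQ$. By duality, the $x_i$ form a basis of the dual of $H^2(G_\Sigma,W)\otimes\cQ$. The extensions $W_i$ split at each $\ell\in\Sigma$. So the $y_j$ lift locally, and hence they have global lifts $\tilde y_{ij}$. Changing these by elements of $\Z[1/\Sigma]^\times\otimes\cO$, we arrange that their components $w_\ell\in\Q_\ell^\times\otimes\cO$ under the local splittings have valuation zero.

By Lemma \ref{lem:frob}\,(b) there are regular $g_1,\dots,g_s$ such that the $h(g_\nu)$ form a basis of $M_{u\times(u+1)}(\cQ)$. Choose corresponding primes $q_{n,\nu}\nmid e_1e_2$, all distinct, with fields $F_{n,\nu}$. The local cohomology of $E[p]$ vanishes at these primes, and their Euler factors are units. The Iwasawa algebra for $LF_{n,1}\cdots F_{n,s}$ is
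\[
\Lambda_n=\Lambda[[X_1,\dots,X_s]]\big/\big((1+X_\nu)^{p^n}-1\big)_\nu .
\]
Its cohomology complex is therefore represented by a matrix $D_n$ that lifts $D$. By Theorem \ref{thm:kato}, some $z_n\in\ker D_n$ lifts $ez$. Lift $D_n$ and $z_n$ to the compact ring $\Lambda[[X]]$ and pass to a convergent subsequence. We obtain lifts $D_\infty$ and $z_\infty$ of $D$ and $ez$ with $D_\infty z_\infty=0$.

Modulo $\p$, the coefficient of $X_\nu$ in $D_n$ induces the Bockstein map $H^1(G_\Sigma,W)\to H^2(G_\Sigma,W)$ of $F_{n,\nu}$. We compute it by Remark \ref{rk:general}. At each prime of $\Sigma$ and each auxiliary prime, we take the full local condition for $W$, its image under the splitting for $W_i$, and zero for $\cO(1)$. Only $q_{n,\nu}$ contributes. By Lemma \ref{lem:limit}, the coefficient of $X_\nu$ in $D_\infty$ thus induces the map with matrix $\pm h(g_\nu)$.

Over $\cQ[[X]]$, it follows that $D_\infty$ is equivalent to the sum of an identity matrix and a $u\times(u+1)$ matrix whose entries form a regular system of parameters. Two maximal minors of this generic matrix form a regular sequence. The local homomorphism $\Lambda_\p\to\Lambda_\p[[X]]$ is flat, with closed fibre $\cQ[[X]]$. So the ideal of maximal minors of $D_\infty$ in $\Lambda_\p[[X]]$ also contains a regular sequence $f_1,f_2$.

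Write $f_i=\lambda_i\cdot z^{\mathrm b}_\infty$, where $z_\infty^{\mathrm b}$ is the vector of signed minors of $D_\infty$. By Cramer's rule, $f_iz_\infty=(\lambda_i\cdot z_\infty)z_\infty^{\mathrm b}$. Hence $f_1(\lambda_2\cdot z_\infty)=f_2(\lambda_1\cdot z_\infty)$. So $f_1$ divides $\lambda_1\cdot z_\infty$, and $z_\infty\in\Lambda_\p[[X]]z_\infty^{\mathrm b}$. Setting $X=0$ gives $\eta\in\Lambda_\p$.

\medskip\noindent\emph{The remaining primes.}
If $\bH^2_{\mathrm{loc}}$ is finite, then Theorem \ref{thm:kato}\,(c) completes the proof. Otherwise, by local duality, $V$ has non-zero invariants over a completion of $L_\infty$ above $p$. They form a line, because that field does not contain $\mu_p$. The decomposition group $\Gamma\times\langle\sigma_p\rangle$ acts on the line through $1+p\Z_p$, so the torsion element $\sigma_p$ acts trivially. Hence $\bH^2_{\mathrm{loc}}\otimes\Q_p\cong\Lambda/(\pi,\sigma_p-1)\otimes\Q_p$, where $\pi=\gamma-\psi$ for a generator $\gamma$ of $\Gamma$ and some $\psi\in1+p\Z_p$. By Theorem \ref{thm:kato}\,(c) and the previous steps, $\pi\eta$ and $(\sigma_p-1)\eta$ are integral.

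The same holds, with the same $\pi$, for the element $\eta'$ attached to $L'=LF_n$, where $F_n$ is as in Proposition \ref{prop:nondeg}. So the image of $\pi\eta'$ in $\Lambda'/\pi=\Z_p[\Gal(L'/\Q)]$ is fixed by $\sigma_p$, and is therefore a multiple of the norm element of $\langle\sigma_p\rangle$. The order of $\sigma_p$ in $\Gal(L'/\Q)$ tends to infinity with $n$. Projecting to $\Lambda$, we find that $\pi\eta\in(\pi,p^k)$ for every $k$. Thus $\eta\in\Lambda$. \qed

\section{Local points and Mazur--Tate elements}\label{s:local}

In this section we write $\theta_m$ in terms of imprimitive elements, and show that these are divisible by the determinants of the complexes of \S\,\ref{s:selmer}.

\subsection{Imprimitive elements}

Put $\mathfrak e_\ell=-\ell\sigma_\ell\Eul_\ell(\sigma_\ell^{-1})=a_\ell-\ell\sigma_\ell-\one(\ell)\sigma_\ell^{-1}$. For a field unramified at $\ell$, this is a non-zero-divisor with augmentation $-n_\ell$. For a datum we define the group ring element $\Theta(K,\Pi,\Phi)$ by
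\begin{equation}\label{Theta}
\chi(\Theta(K,\Pi,\Phi))=\frac{\mathfrak g(\chi)L(E,\bar\chi,1)}{\Omega}\prod_{\ell\in\Pi,\ \ell\nmid f_\chi}(1-\chi(\ell))\prod_{\ell\in\Phi,\ \ell\nmid f_\chi}\chi(\mathfrak e_\ell).
\end{equation}
Let $\epsilon_\ell$ be the idempotent of the inertia group at $\ell$. For $\ell\notin\Pi$ that group has order dividing $\ell-1$. So $(\ell-1)\epsilon_\ell$ lies in $R$, and it has augmentation $\ell-1$.

\begin{lem}\label{lem:decomp}
For admissible $m$, with $\Pi$ and $\Phi$ as in the introduction,
\[
\theta_m=\sum_{\Psi\subseteq\Phi}\Big(\prod_{\ell\in\Phi\setminus\Psi}(\ell-1)\epsilon_\ell\sigma_\ell\Big)\Theta(K_{m_\Psi},\Pi,\Psi),
\]
where $\sigma_\ell$ and the last factor are lifted arbitrarily to level $m$.
\end{lem}

\begin{proof}
By Birch's formula and the norm relations \cite[Ch.~1]{MT87},
\begin{equation}\label{birch}
\chi(\theta_m)=\frac{\mathfrak g(\chi)L(E,\bar\chi,1)}{\Omega}\prod_{\ell\mid m,\ \ell\nmid f_\chi}\big(a_\ell-\chi(\ell)-\one(\ell)\bar\chi(\ell)\big).
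\end{equation}
The factor at $\ell\in\Pi$ is $1-\chi(\ell)$, and the factor at $\ell\in\Phi$ is $\chi(\mathfrak e_\ell)+(\ell-1)\chi(\ell)$. Now expand the product.
\end{proof}

\begin{rk}\label{rk:levels}
Suppose that some $\ell\in\Phi\setminus\{p\}$ divides $m$ to the exact power $k\ge2$. The norm relations give the same formula, with an extra factor $a_{\ell^{k-1}}$ if $\ell\in\Psi$, and with $a_{\ell^{k-1}}\sigma_\ell-\one(\ell)a_{\ell^{k-2}}$ in place of $\sigma_\ell$ if $\ell\notin\Psi$. Here $m_\Psi$ is the part of $m$ prime to $\Phi\setminus\Psi$. So Theorem \ref{main}\,(a) holds at such levels once the augmentations of these factors are inserted in (\ref{disc}).
\end{rk}

\subsection{A construction of local points}\label{s:points}

Fix $\Pi$ and $\Sigma\supseteq\Pi$. Let $M$ be the product of the primes in $\Sigma\setminus\{p\}$. Let $n\ge1$ if $p\in\Pi$, and $n=0$ otherwise. From now on $L=K_{Mp^n}$ and, in the rest of this section, $R=\Z_p[\Gal(L/\Q)]$.

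Suppose for the moment that $p\in\Pi$. Let $\Lambda_p\cong\Z_p[[X_1,X_2]]$ be the Iwasawa algebra of the maximal abelian pro-$p$ extension of $\Q_p$. The groups $H^i(\Q_p,\mu_p)$ have dimensions $0,2,1$, and $H^2(\Q_p,\Lambda_p(1))=\Z_p$. So $\RG(\Q_p,\Lambda_p(1))$ is represented by $(\xi_1,\xi_2)\colon\Lambda_p^2\to\Lambda_p$, where $\xi_1,\xi_2$ generate the augmentation ideal. Its $H^1$ is generated by $(\xi_2,-\xi_1)$. By base change,
\begin{equation}\label{Up}
U_p\cong\big[R^2\xrightarrow{(\xi_1,\xi_2)}R\big].
\end{equation}
Let $u^{\mathrm b}\in H^1(U_p)=(L_p^\times)^\wedge$ be the class of $(\xi_2,-\xi_1)$. Then $Ru^{\mathrm b}$ consists of the elements whose components are universal norms from the maximal abelian pro-$p$ extension of $\Q_p$. By local class field theory, these are the elements whose components have trivial norm to $\Q_p$.

\begin{lem}\label{lem:points}
There is a point $d\in E_1(L_p)$ such that, for every $\chi$,
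\[
\sum_\sigma\chi(\sigma)\,\sigma\log_\omega(d)=\mathfrak g(\chi)\prod_{\ell\in\Sigma,\ \ell\nmid f_\chi}t_\ell(\chi),\qquad
t_\ell(\chi)=\begin{cases}-\ell\chi(\ell)&\text{if }\ell\notin\Pi,\\-\chi(\ell)&\text{if }\ell\in\Pi\setminus\{p\},\\ \dfrac{1-\chi(p)}{1-\bar\chi(p)/p}&\text{if }\ell=p\in\Pi.\end{cases}
\]
If $p\notin\Pi$, then $d$ is an $R$-basis of $E_1(L_p)$. If $p\in\Pi$, then $d$ is the image of an element of $Ru^{\mathrm b}$.
\end{lem}

\begin{proof}
For $\ell\mid M$, the element $1+(\ell-1)\epsilon_\ell$ is a unit of $R$. Its value at $\chi$ is $1$ if $\ell\mid f_\chi$, and $\ell$ otherwise. So it is enough to obtain the factor $-\chi(\ell)$ at every $\ell\ne p$. We use the formula $\sum_{a\in(\Z/k)^\times}\chi(a)\zeta_k^a=\mu(k/f_\chi)\chi(k/f_\chi)\mathfrak g(\chi)$ for $f_\chi\mid k$.

Suppose $p\notin\Pi$. Then $p$ is unramified in $L$, and $\log_\omega$ identifies $E_1(L_p)$ with the free $R$-module $p\cO_L\otimes\Z_p$. The element $p\Tr_{\Q(\zeta_M)/L}\zeta_M$ is a basis, as its trace to $\Q$ is $\pm p$. Multiplication by the unit $-\sigma_p$ of $R$ gives the required factor at $p$.

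Suppose $p\in\Pi$, and put $\cO_M=\Z_p\otimes\Z[\zeta_M]$. A norm-compatible system of principal units $u_k\in\cO_M[\zeta_{p^k}]$ has a Coleman power series $g$, with $u_k=(\sigma_p^{-k}g)(\zeta_{p^k}-1)$. The map to $\cO_M[[X]]^{\psi=0}$ given by $(1-\varphi/p)\log g$ has as cokernel a sum of copies of $\Z_p(1)$ \cite{Col,PR90}. The inertia subgroup of order $p-1$ has no invariants on this cokernel. So the average of $\zeta_M(1+X)^{1/M}$ under that subgroup comes from a system $(u_k)$. Let $u\in L_p^\times$ be the norm of $u_n$. Iterating the equation for $\log g$ gives
\[
\log u=\Tr_{\Q(\zeta_{Mp^n})/L}\Big(\sum_{k=0}^{n-1}p^{-k}\zeta_{Mp^{n-k}}+p^{-n}(1-\sigma_p/p)^{-1}\zeta_M\Big).
\]
If $p\mid f_\chi$, then only the term with $p^{n-k}\,\|\,f_\chi$ contributes to the $\chi$-component, and it has the required value. If $p\nmid f_\chi$, then the term $k=n-1$ and the last term contribute. Together they give the factor
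\[
-\chi(p)+\frac{1-1/p}{1-\bar\chi(p)/p}=t_p(\chi).
\]
This vanishes if $\chi$ is trivial on the decomposition group at $p$. So the components of $u$ have trivial norm to $\Q_p$, and $u\in Ru^{\mathrm b}$. Finally, Tate uniformisation identifies $\log_\omega$ with $\log$ up to a factor in $\Z_p^\times$.
\end{proof}

\subsection{Determinantal ideals}

The field $L$ lies in $K_M\Q_\infty$. We continue to write $D$ and $\eta$ for the images over $R$ of the objects of \S\,\ref{s:kato}. By duality, $\RG_c(T_R)$ is represented by $D^{\mathrm t}\colon R^t\to R^{t+1}$. For $d'\in E(L_p)^\wedge$, let $v(d')\in R^{t+1}$ be a lift of the image of $d'$ in $H^2_c(T_R)$. Write $(\ ,\ )$ for the local Tate pairing. With suitable choices of signs,
\begin{equation}\label{Pz}
\cP(d'):=\sum_\sigma(z_{L,\Sigma},\sigma d')\,\sigma=\eta\cdot\det\big(D^{\mathrm t}\,|\,v(d')\big).
\end{equation}
Since $(z,d')=\Tr(\exp^*_\omega(z)\log_\omega(d'))$, Theorem \ref{thm:kato}\,(a) gives
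\begin{equation}\label{Pchi}
\chi(\cP(d'))=\frac{L_\Sigma(E,\bar\chi,1)}{\Omega}\sum_\sigma\chi(\sigma)\,\sigma\log_\omega(d').
\end{equation}

\begin{prop}\label{prop:div}
Let $D'$ be a square matrix that represents $C(L,\Pi,\Sigma\setminus\Pi)$. Then $\Theta(L,\Pi,\Sigma\setminus\Pi)=\eta'\det D'$ for some $\eta'\in R$. If $\Pi=\emptyset$, one can take $D'=(D^{\mathrm t}\,|\,v(d))$ and $\eta'=\eta$.
\end{prop}

\begin{proof}
Let $C^{(p)}$ be the Selmer complex with the condition $U_p$ at $p$ and the condition $0$ elsewhere. If $p\notin\Pi$, it is represented by $(D^{\mathrm t}\,|\,v(d))$. If $p\in\Pi$, then by (\ref{Up}) it is represented by a matrix
\[
\begin{pmatrix}D^{\mathrm t}&v_1&v_2\\0&\xi_1&\xi_2\end{pmatrix},
\]
whose determinant is $\pm\det(D^{\mathrm t}\,|\,\xi_2v_1-\xi_1v_2)=\pm\det(D^{\mathrm t}\,|\,v(u^{\mathrm b}))$. In both cases $\cP(d)$ is an $R$-multiple of the determinant $\Delta$ of the matrix, by (\ref{Pz}), Theorem \ref{thm:det} and Lemma \ref{lem:points}.

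Let $\ell\in\Pi\setminus\{p\}$. The pro-$p$ tame inertia group and a Frobenius lift have generators $\iota,\phi$ with the single relation $\phi\iota=\iota^\ell\phi$. We use the same letters for their actions on $\Z_p(1)_R$. Then $\iota^{\ell-1}=1$, and $U_\ell$ is represented in degrees $0,1,2$ by
\[
R\xrightarrow{(\iota-1,\ \phi-1)}R^2\xrightarrow{(\phi-(1+\iota+\dots+\iota^{\ell-1}),\ 1-\iota)}R .
\]
At a character $\chi$, the first map is non-zero and the second is $\lambda_\ell(\chi)\cdot(\phi-1,\,1-\iota)$. Here $\lambda_\ell(\chi)=1$ if $\ell\mid f_\chi$. Otherwise $\iota=1$ and $\phi=\ell\chi(\ell)$, so that
\[
\lambda_\ell(\chi)=\frac{\phi-\ell}{\phi-1}=\frac{1-\bar\chi(\ell)}{1-\bar\chi(\ell)/\ell}.
\]
If $\lambda_\ell(\chi)\ne0$, then the complex is acyclic at $\chi$, with determinant $\lambda_\ell(\chi)$ up to a fixed sign.

The triangle $C^{(p)}\to C(L,\Pi,\Sigma\setminus\Pi)\to\bigoplus_{\ell\in\Pi\setminus\{p\}}U_\ell$ gives an isomorphism of determinant modules over $R$ that is compatible with base change \cite{KM}. So there is a unit $\varepsilon\in R^\times$ such that
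\[
\chi(\det D')=\chi(\varepsilon\Delta)\prod_{\ell\in\Pi\setminus\{p\}}\lambda_\ell(\chi)
\]
whenever all three complexes are acyclic at $\chi$. At the other characters both sides vanish. Indeed, if $\lambda_\ell(\chi)=0$, then $H^2$ of the middle complex surjects onto $H^2(U_\ell)\neq0$ at $\chi$. If no $\lambda_\ell(\chi)$ vanishes, then the first two complexes are isomorphic at $\chi$.

Finally, (\ref{Pchi}) and Lemma \ref{lem:points} show that $\chi(\cP(d))\prod\lambda_\ell(\chi)=\chi(\Theta(L,\Pi,\Sigma\setminus\Pi))$ for all $\chi$. Both claims follow.
\end{proof}

\section{Congruences for Mazur--Tate elements}

\subsection{A constant for each set of split primes}

\begin{prop}\label{prop:const}
For each $\Pi$ there is $c_\Pi\in\Q_p$ such that, for every datum $(K,\Pi,\Phi)$, one has $c_\Pi J\in\Z_p$, $\Theta(K,\Pi,\Phi)\in I^\rho$ and
\[
\Theta(K,\Pi,\Phi)\equiv(-1)^{|\Phi|}(c_\Pi J)\det\big(\langle x_i,y_j\rangle\big)\pmod{I^{\rho+1}} .
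\]
One can take $c_\emptyset\in\eta_0\,|\Sha[p^\infty]_{/\mathrm{div}}|\,\Z_p^\times$, where $\eta_0$ is the augmentation of the element $\eta$ attached to $\Q_\infty$.
\end{prop}

\begin{proof}
Fix $\Sigma$ and $L$ as in \S\,\ref{s:points}, and $D'$ and $\eta'$ as in Proposition \ref{prop:div}. The family $x=(x_i)$ is a basis of $\ker(D'_0)\otimes\Q_p$. With $\delta$ from Proposition \ref{prop:bock} and $\kappa$ from Lemma \ref{lem:lead}, define $c'\in\Q_p$ by
\begin{equation}\label{cprime}
\eta_0'\,\kappa(D_0';x,\delta)=c'\,\tau^{-2}\prod_{\ell\notin\Pi}\Tam_\ell\prod_{\ell\in\Sigma\setminus\Pi}(-n_\ell).
\end{equation}
We first show that $c'$ has the required properties for all data with $K\subseteq L$ and $\Phi\subseteq\Sigma$.

Put $\Xi=\Sigma\setminus(\Pi\cup\Phi)$ and $R=\Z_p[\Gal(K/\Q)]$. The image of $D'$ over $R$ represents $C(K,\Pi,\Sigma\setminus\Pi)$. The natural map from this complex to $C(K,\Pi,\Phi)$ has cone $\bigoplus_{\ell\in\Xi}H_\ell[-1]$, where $H_\ell=\widetilde E^{\mathrm{ns}}(\cO_K/\ell)\otimes\Z_p$. If $\ell=p$ is additive, then $H_\ell\cong R/p$. Otherwise, by Lang's theorem, $H_\ell$ is the cokernel of $1-\mathrm{Frob}_\ell\otimes\sigma_\ell$ on $T_p(\widetilde E^{\mathrm{ns}})\otimes R$. In each case $H_\ell$ has a square presentation whose determinant is a unit multiple of $\mathfrak e_\ell$.

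By Lemma \ref{lem:factor} we can write $D'=D''Z$ over $R$, where $D''$ represents $C(K,\Pi,\Phi)$ and $\det Z=\prod_{\ell\in\Xi}\mathfrak e_\ell$. By (\ref{Theta}), the image of $\Theta(L,\Pi,\Sigma\setminus\Pi)$ in $R$ is $\Theta(K,\Pi,\Phi)\det Z$. Cancelling this non-zero-divisor gives
\[
\Theta(K,\Pi,\Phi)=\eta'\det D''.
\]
By Lemma \ref{lem:lead} and Proposition \ref{prop:bock}, this element lies in $I^\rho$. Its class modulo $I^{\rho+1}$ is $\det(\langle x_i,y_j\rangle)$ times the $p$-adic integer
\begin{equation}\label{coeff}
\eta_0'\,\kappa(D_0'';y,\delta)=\frac{\eta_0'\,\kappa(D_0';x,\delta)}{\det(y/x)\prod_{\ell\in\Xi}(-n_\ell)}=(-1)^{|\Phi|}c'J .
\end{equation}

Now let $\Sigma$, and $n$ if $p\in\Pi$, increase so that every datum is eventually covered. The datum $(\Q,\Pi,\emptyset)$ shows that the numbers $c'$ are bounded. For each datum the required properties define a closed subset of $\Q_p$. So we may take $c_\Pi$ to be any accumulation point of the $c'$.

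If $\Pi=\emptyset$, then $\eta'_0$ is a unit multiple of $\eta_0$. The last claim follows from (\ref{coeff}) with $\Phi=\emptyset$, Lemma \ref{lem:lead} and Lemma \ref{lem:complex}\,(d).
\end{proof}

\subsection{Comparison of the constants}

\begin{prop}\label{prop:rigid}
One has $c_\Pi=c_\emptyset$ for every $\Pi$.
\end{prop}

\begin{proof}
Take $q_n$ and $F_n$ from Proposition \ref{prop:nondeg}. Write $\Theta_\Pi$, $J_\Pi$ and $\Delta_\Pi=\det(\langle x_i,y_j\rangle)$ for the objects attached to $(F_n,\Pi,\{q_n\})$, and similarly with $\emptyset$ in place of $\Pi$. Put $\Tam_\Pi=\prod_{\ell\in\Pi}\Tam_\ell$ and $\varpi=\prod_{\ell\in\Pi}(1-\sigma_\ell)$. The primes of $\Pi$ are unramified in $F_n$, so $\Theta_\Pi=\varpi\Theta_\emptyset$.

Lift the basis of $B(\emptyset,\{q_n\})$ to $B(\Pi,\{q_n\})$ by means of the isomorphisms $\Z_\ell^\times\cong E_0(\Q_\ell)$, and add the $q_{E,\ell}$. Let $\nu\in\Z_p$ be the determinant of this family in the basis of $B(\Pi,\{q_n\})$. Then $\nu$ divides $\Tam_\Pi$, and $\Tam_\Pi J_\Pi=\nu J_\emptyset$. In particular $c_\Pi J_\emptyset\in\Z_p$.

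By (\ref{qpair}), the element $q_{E,\ell}$ pairs trivially with every member of the family but itself, and $\langle q_{E,\ell},q_{E,\ell}\rangle=\Tam_\ell(1-\sigma_\ell)$ in $I/I^2$. Since $s_\ell(\Z_\ell^\times)\subseteq\cG(\Z_\ell)$, the pairings of $x_1,\dots,x_{r_p}$ with the lifted basis are the same for both data. The matrix is thus block triangular, and $\nu\Delta_\Pi=\Tam_\Pi\varpi\Delta_\emptyset$. Applying Proposition \ref{prop:const} to both sides of $\Tam_\Pi\Theta_\Pi=\Tam_\Pi\varpi\Theta_\emptyset$, we obtain
\[
\big((c_\Pi-c_\emptyset)J_\emptyset\big)\cdot\Tam_\Pi\,\varpi\,\Delta_\emptyset=0\quad\text{in }I^\rho/I^{\rho+1}.
\]
By Proposition \ref{prop:nondeg}, the sequences $\varpi$ and $\Delta_\emptyset$ have bounded valuation. So does $J_\emptyset$, which divides $\Tam\cdot n_{q_n}$. Letting $n$ tend to infinity proves the claim.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

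Put $c=c_\emptyset\in\Z_p$. By Propositions \ref{prop:const} and \ref{prop:rigid}, the element $\Theta(K_{m_\Psi},\Pi,\Psi)$ lies in $I^\rho$ and has class $(-1)^{|\Psi|}c\,\Reg(\Pi,\Psi)$. The ring $R$ acts on $I^\rho/I^{\rho+1}$ through the augmentation. So Lemma \ref{lem:decomp} gives the containment and the congruence in (a).

If $r_p=0$, then $c$ is determined by the level $m=1$, where $\Disc_1=\Tam/\tau^2\in\Z_p$. If $r_p>0$, then $\Disc_{q_n}=-\Reg(\emptyset,\{q_n\})$ has unbounded order by Proposition \ref{prop:nondeg}. So $c$ is unique in both cases.

Claim (b) follows from the last assertion of Proposition \ref{prop:const}, because $\eta\in\Z_p[[\Gamma]]$ is a unit if and only if $\eta_0$ is.

For (c), apply Proposition \ref{prop:nondeg} with a set $\Sigma$ that contains the prime divisors of $m$. By (\ref{birch}), the image of $\theta_{mq_n}$ in $\Z_p[\Gal(F_n/\Q)]$ is that of
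\[
\theta_{q_n}\prod_{\ell\mid m}\big(a_\ell-\sigma_\ell-\one(\ell)\sigma_\ell^{-1}\big).
\]
The factor at $\ell$ is $1-\sigma_\ell$ if $\ell\in\Pi$, and $-\sigma_\ell^{-1}(1-\sigma_\ell)^2$ if $\ell$ is good with $a_\ell=2$. In all other cases its augmentation is a non-zero integer independent of $n$. Since $c\ne0$, the class of $\theta_{q_n}$ in degree $r_p$ has bounded valuation. (If $r_p=0$, this class is $(a_{q_n}-2)c\,\Tam/\tau^2$.) So for large $n$ the product is non-zero in degree $r_p+\spl(m)+2b(m)$. This applies to every prime with a Frobenius element close enough to $g$, and these primes have positive density.

Finally, if $\ell\mid m$ is good with $a_\ell=2$ and $\ell\not\equiv1\pmod p$, then $G_{mq}=G_{mq/\ell}$ and $\theta_{mq}=-\sigma_\ell^{-1}(1-\sigma_\ell)^2\theta_{mq/\ell}$. The last assertion of (c) therefore follows from (a). \qed

\subsection{The proof of Theorem \ref{main2}}

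Claim (a) is the case $m=1$ of Theorem \ref{main}\,(a). For the other claims take $\Pi=\emptyset$. Since $c$ is an accumulation point of the constants $c'$ of (\ref{cprime}), we may work with one such $c'$. We have $D'_0=(D_0^{\mathrm t}\,|\,v(d)_0)$ and $\eta'=\eta$. By Lemma \ref{lem:points}, $\log_\omega(\Tr d)=\prod_{\ell\in\Sigma}(-\ell)$. So (\ref{cprime}) becomes
\begin{equation}\label{cfinal}
\frac{\eta_0\,\kappa(D_0';x,\delta)}{\log_\omega(\Tr d)}=c'\,\frac{\Tam}{\tau^2}\prod_{\ell\in\Sigma}\Eul_\ell(1).
\end{equation}

Suppose that $p$ is good ordinary and $r_p=r$. The construction of the Coleman map (see \cite[Appendix]{Ru}) provides norm-compatible points $d_n\in E_1(\Q_{(n),p})$ and a non-zero $k\in\Z_p$ with the following properties. For $\chi$ of conductor $p^j>1$ one has $\sum\chi(\sigma)\sigma\log_\omega(d_n)=k\alpha^{-j}\mathfrak g(\chi)$, and $\log_\omega(d_0)=k(1-\alpha^{-1})^2/\Eul_p(1)$. Formulas (\ref{Pz}) and (\ref{Pchi}) hold over $\Q_{(n)}$ as well. So $\cP(d_n)$ is the image of the $p$-adic $L$-function multiplied by $k\prod_{\ell\in\Sigma\setminus\{p\}}\Eul_\ell(\sigma_\ell^{-1})$.

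The matrix $(D^{\mathrm t}\,|\,v(d_n))$ represents the Selmer complex with condition $U(Rd_n)$ at $p$ and $0$ at the other primes of $\Sigma$. We may choose $v(d_n)$ with augmentation $v(d)_0\log_\omega(d_0)/\log_\omega(\Tr d)$. By compactness, $(d_n)$ lifts to a norm-compatible system $(\tilde d_n)$ in $\cG_1$. We apply Remark \ref{rk:general} with the condition $U(R\tilde d_n)$ for $T_x$. The local lifts at $p$ are then universal norms. So the resulting pairing is Schneider's height \cite{Sch}, which is the canonical $p$-adic height \cite{MT83}. We now apply Lemma \ref{lem:lead} to (\ref{Pz}), use (\ref{cfinal}), and let $n$ tend to infinity. This gives
\[
k\prod_{\ell\in\Sigma\setminus\{p\}}\Eul_\ell(1)\cdot\frac{L_p^{(r)}(E,1)}{r!}=\log_\omega(d_0)\,c'\,\frac{\Tam}{\tau^2}\prod_{\ell\in\Sigma}\Eul_\ell(1)\cdot\Reg_p ,
\]
which is (b).

Suppose that $E$ has analytic rank one. Then $r_p=r=1$ by the theorem of Gross--Zagier and Kolyvagin, and we take $x_1=P$. The corresponding vector in $\ker(D'_0)\otimes\Q_p$ has last coordinate $\lambda=\pm\log_\omega(P)/\log_\omega(\Tr d)$. Taking $Y=(0\,|\,v)$ in Lemma \ref{lem:lead} gives $\det(D_0^{\mathrm t}\,|\,v)=\kappa(D'_0;x,\delta)\lambda\,\delta_1(v)$ for all $v$. The functional $\eta_0\det(D_0^{\mathrm t}\,|\,\cdot)$ is the pairing with $z_{\Q,\Sigma}$, and $\delta_1$ is the pairing with $\pm P$. By (\ref{cfinal}),
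\[
z_{\Q,\Sigma}=\varepsilon\,c'\,\frac{\Tam}{\tau^2}\prod_{\ell\in\Sigma}\Eul_\ell(1)\cdot\log_\omega(P)\cdot P .
\]
The sign $\varepsilon$ depends only on conventions, and not on $E$ or $p$. Thus (\ref{PR}) is equivalent to $c=\varepsilon\,\Sha_{\mathrm{an}}$.

To find $\varepsilon$, take the curve $y^2+y=x^3-x$ and the ordinary prime $5$. Here (\ref{PR}) holds by \cite{BPS}, and $\Reg_5\neq0$ by \cite{MST}. Claim (b) and the $p$-adic Gross--Zagier formula \cite{PR87} give $c=\Sha_{\mathrm{an}}$. Hence $\varepsilon=1$, which proves (c). \qed

\appendix
\section{Some general algebra}

Let $R=\Z_p[G]$ for a finite abelian $p$-group $G$.

\begin{lem}\label{lem:lead}
Let $D_0$ be a square matrix over $\Z_p$. Let $y=(y_1,\dots,y_\rho)$ be a basis of $\ker(D_0)\otimes\Q_p$, and $\delta$ a basis of $\Hom(\coker D_0,\Q_p)$. There is a unique $\kappa=\kappa(D_0;y,\delta)\in\Q_p^\times$ such that, for a matrix $Y$ of indeterminates,
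\[
\det(D_0+Y)=\kappa\det\big(\delta_i(Yy_j)\big)+(\text{terms of degree}>\rho).
\]
For another basis $x$, and for $Z_0$ with non-zero determinant, one has
\[
\kappa(D_0;x,\delta)=\det(y/x)\,\kappa(D_0;y,\delta),\qquad\kappa(D_0Z_0;Z_0^{-1}y,\delta)=\det(Z_0)\,\kappa(D_0;y,\delta).
\]
Suppose that $y$ and $\delta$ are $\Z_p$-bases of $\ker D_0$ and $\Hom(\coker D_0,\Z_p)$. Then $\kappa$ is a unit multiple of $|(\coker D_0)_{\mathrm{tor}}|$. Moreover, for every lift $D$ of $D_0$ to $R$, with Bockstein map $\beta$, one has $\det D\in I^\rho$ and $\det D\equiv\kappa\det(\delta_i(\beta y_j))\pmod{I^{\rho+1}}$.
\end{lem}

\begin{proof}
Put $D_0$ in Smith normal form. The lowest term of $\det(D_0+Y)$ is then the product of the non-zero diagonal entries and the complementary $\rho\times\rho$ minor of $Y$. This gives the existence and the valuation of $\kappa$. The transformation rules follow from the defining identity. For the last claim, substitute $Y=D-D_0$, which has entries in $I$, and note that $Yy_j$ represents $\beta y_j$.
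\end{proof}

\begin{lem}\label{lem:factor}
Let $C'\to C''\to H[-1]\to$ be an exact triangle, where $C'$ and $C''$ are represented by square matrices in degrees $1$ and $2$. Suppose that $H$ has a square presentation whose determinant is a non-zero-divisor $\mathfrak e$. Then every square matrix $D'$ that represents $C'$ factors as $D'=D''Z$, where $D''$ represents $C''$, the pair $(Z,\mathrm{id})$ represents $C'\to C''$, and $\det Z=\mathfrak e$.
\end{lem}

\begin{proof}
Let $D'$ have size $n$, and resolve $H$ by $R^k\to R^k$. The cone of $H[-2]\to C'$ represents $C''$. It has the form $R^k\to R^n\oplus R^k\to R^n$ in degrees $0,1,2$. As $H^0(C''\otimes^{\mathbb L}_R\F_p)=0$, the first map is split injective. So its cokernel $F$ is free of rank $n$. Let $D''\colon F\to R^n$ be the induced map and $Z\colon R^n\to F$ the natural one. Then $D'=D''Z$ and $\coker Z=H$. Hence $\det Z$ and $\mathfrak e$ generate the same ideal, and a suitable basis of $F$ makes them equal.
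\end{proof}

\end{document}
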